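\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mN}{\mathfrak{m}_N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Critical and supercritical chaos from the C$\beta$E]{Critical and supercritical chaos from the characteristic polynomial of the circular $\beta$-ensemble}
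\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\beta>0$ we find the limits of all critical and supercritical positive powers of the modulus of the C$\beta$E characteristic polynomial, viewed as measures on the circle. The critical power, divided by its mean and multiplied by $\sqrt{\log N}$, converges to critical Gaussian multiplicative chaos. Every larger power converges, after a deterministic normalization, to a purely atomic stable measure whose intensity is the critical chaos. The same holds for exponentials of the eigenvalue counting function.
\end{abstract}

\maketitle

\section{Introduction}

The circular $\beta$-ensemble (C$\beta$E) is the law of $N$ angles $\vartheta_j\in\T=\R/2\pi\Z$ with density proportional to $\prod_{j<k}|e^{i\vartheta_j}-e^{i\vartheta_k}|^\beta$. For $\beta=2$ it describes the eigenvalues of a Haar unitary matrix (the CUE). Put $P_N(z)=\prod_j(1-ze^{-i\vartheta_j})$, and let $X_N(\theta)$ be either of the fields
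\[
\log|P_N(e^{i\theta})|,\qquad\qquad \im\log P_N(e^{i\theta})=\sum_j\im\log\big(1-e^{i(\theta-\vartheta_j)}\big).
\]
Each converges, as a random distribution, to a centered Gaussian field $X$ with covariance $-\beta^{-1}\log|e^{i\theta}-e^{i\theta'}|$. Let $\gamma_c=\sqrt{2\beta}$. For $0<\gamma<\gamma_c$, let $\mu_\gamma=e^{\gamma X-\frac{\gamma^2}{2}\E X^2}\frac{d\theta}{2\pi}$ be the Gaussian multiplicative chaos of $X$. We normalize the critical chaos by
\begin{equation}\label{eq:crit}
\mu'=\lim_{\epsilon\downarrow0}\frac{\mu_{(1-\epsilon)\gamma_c}}{2\epsilon}.
\end{equation}
Finally let $\mN=\gamma_c^{-1}(2\log N-\frac32\log\log N)$. We prove the following.

\begin{theorem}\label{th:main}
Let $\beta>0$. As $N\to\infty$, the following limits hold in law for the weak topology on measures on $\T$.
\begin{enumerate}
\item[(i)] At the critical exponent,
\[
\sqrt{\pi\log N}\,\frac{e^{\gamma_cX_N(\theta)}}{\E e^{\gamma_cX_N(\theta)}}\frac{d\theta}{2\pi}\longrightarrow\mu'.
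\]
\item[(ii)] For every $\gamma>\gamma_c$ there is a constant $c_\gamma\in(0,\infty)$, depending also on $\beta$ and on the choice of field, such that
\[
M_{N,\gamma}:=Ne^{\gamma(X_N(\theta)-\mN)}\frac{d\theta}{2\pi}\longrightarrow M_\gamma,
\]
where, for continuous $f\ge0$,
\begin{equation}\label{eq:stable}
\E\big[e^{-M_\gamma(f)}\,\big|\,X\big]=\exp\big(-c_\gamma\,\mu'(f^{\gamma_c/\gamma})\big).
\end{equation}
\end{enumerate}
In the coupling of Section \ref{sec:defs}, the limit in {\rm(i)} holds in probability, and the limit in {\rm(ii)} holds jointly with $X$.
\end{theorem}

Formula \eqref{eq:stable} says that $M_\gamma=\sum_iz_i\delta_{\tau_i}$, where, given $X$, the pairs $(\tau_i,z_i)$ form a Poisson process with intensity a constant multiple of $\mu'(d\tau)\,z^{-1-\gamma_c/\gamma}dz$. For the modulus of the CUE polynomial we have $\gamma_c=2$ and $M_{N,\gamma}=N^{1-\gamma}(\log N)^{3\gamma/4}|P_N|^\gamma\frac{d\theta}{2\pi}$.

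Together with the subcritical theorem of \cite{LN}, Theorem \ref{th:main} covers every $\gamma>0$ for every $\beta>0$. For $\im\log P_N$, negative exponents follow by the reflection $\vartheta_j\mapsto-\vartheta_j$. The function $|P_N|^\gamma$ is integrable only for $\gamma>-1$, so for $\beta\geq1/2$ no real exponent is left. We do not treat $|P_N|^\gamma$ for $\beta<1/2$ and $-1<\gamma\le-\gamma_c$, and we do not compute $c_\gamma$.

\subsection{Background and motivation}

For the CUE, convergence of $|P_N|^\gamma/\E|P_N|^\gamma$ to $\mu_\gamma$ was proved by Webb \cite{W} for $\gamma<\sqrt2$, and by Nikula, Saksman and Webb \cite{NSW} for $\gamma<2$. The latter paper raises the critical case as a problem. (The exponent is called $\beta$ there.) Lambert and Najnudel \cite{LN} extended the subcritical result to all $\beta>0$, to both fields, and to negative exponents.

What is known at and beyond criticality mostly concerns the maximum. Arguin, Belius and Bourgade \cite{ABB} found its leading order for the CUE, together with the leading order of the free energy. Chhaibi, Madaule and Najnudel \cite{CMN} proved that $\max X_N-\mN$ is tight. Paquette and Zeitouni \cite{PZ} proved that it converges in law, and approximated the landscape near the maximum by decorated Poisson processes driven by a derivative martingale. Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ} recently identified the limit of that martingale as a multiple of $\mu'$. These last two papers are the closest to ours. The derivative martingale is built from orthogonal polynomials and carries a random linear weight, whereas Theorem \ref{th:main} concerns powers of $P_N$ itself with deterministic normalizations. To our knowledge both parts of the theorem are new, also for $\beta=2$. Critical chaos for a different model, complex i.i.d.\ matrices, is considered in \cite{CFG}.

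For Gaussian fields, the analogue of (i) is the Seneta--Heyde normalization of \cite{DRSV}, which follows \cite{AS} for branching random walks. The analogue of (ii) is due to Madaule, Rhodes and Vargas \cite{MRV} and to Biskup and Louidor \cite{BL}.

The mass $\mu'(\T)$ has the law of $1/\mathbf e$, with $\mathbf e$ a standard exponential variable (Theorem \ref{th:quoted}). The identity $\int_0^\infty e^{-y-u/y}dy=2\sqrt uK_1(2\sqrt u)$ and the usual description of the normalized jumps of a stable subordinator then give the following.

\begin{corollary}
The total mass in Theorem {\rm\ref{th:main}(i)} converges in law to $1/\mathbf e$. For $\gamma>\gamma_c$ and $\lambda>0$,
\[
\E e^{-\lambda M_{N,\gamma}(\T)}\longrightarrow2\sqrt u\,K_1(2\sqrt u),\qquad u=c_\gamma\lambda^{\gamma_c/\gamma}.
\]
The Gibbs measure $M_{N,\gamma}/M_{N,\gamma}(\T)$ converges in law to $\sum_ip_i\delta_{\tau_i}$. Here $(p_i)$ has the Poisson--Dirichlet law ${\rm PD}(\gamma_c/\gamma,0)$ and is independent of $(\tau_i)$, which given $X$ is an i.i.d.\ sample from $\mu'/\mu'(\T)$.
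\end{corollary}

Up to the value of $c_\gamma$, this is the low temperature law of the partition function predicted by the freezing scenario of \cite{FB,FHK,FK}.

\subsection{Outline of the article}

We use the representation of the C$\beta$E by orthogonal polynomials \cite{KN}, in which the field at one point is a random walk. The difficulty is that the walks at different points are all driven by the same variables. Our main tool is a variance bound, Lemma \ref{le:bessel}, which extracts the needed decorrelation from Bessel's inequality for the orthogonal polynomials themselves. It gives a law of large numbers for the level sets of the field. After that, only a bounded range of scales remains, where a qualitative independence statement suffices.

Section \ref{sec:defs} states the estimates we need, and Section \ref{sec:mainproof} derives Theorem \ref{th:main} from them. The estimates are proved in Sections \ref{sec:barrier}--\ref{sec:points}. Several ideas are borrowed. The barrier method and the use of polynomial regularity come from \cite{CMN}, and decomposing a path at its minimum is as in \cite{A}. Separating off the last few scales is the strategy of \cite{PZ}. Treating the different critical normalizations together is in the spirit of \cite{Lac}, and the level set asymptotics have an analogue for branching Brownian motion in \cite{CHL}. We do not use the results of \cite{CMN,PZ,LNPZ}.

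\section{Definitions and required estimates}\label{sec:defs}

We put $\sigma=1$ for the first field and $\sigma=-i$ for the second, so that $X_N=\re(\sigma\log P_N)$. We abbreviate $\int F=\int_0^{2\pi}F(\theta)\frac{d\theta}{2\pi}$ and write $d(\theta,\theta')$ for the distance on $\T$. A \emph{test function} is a continuous function or a step function on $\T$. The constants $c,C$ may depend on $\beta$ and on the fixed functions under consideration.

Let $\eta,\alpha_0,\alpha_1,\dots$ be independent and rotation invariant, with $|\eta|=1$ and $\Prob(|\alpha_k|^2>x)=(1-x)^{\beta(k+1)/2}$. Let $\F_k$ be generated by $\alpha_0,\dots,\alpha_{k-1}$. Starting from $\Phi_0=\Phi_0^*=1$, define
\begin{equation}\label{eq:szego}
\Phi_{k+1}=z\Phi_k-\overline{\alpha_k}\Phi_k^*,\qquad\Phi_{k+1}^*=\Phi_k^*-\alpha_kz\Phi_k.
\end{equation}
By \cite{KN}, $\Phi_{N-1}^*-\eta z\Phi_{N-1}$ has the law of $P_N$, and we take it as the definition of $P_N$. The polynomial $\Phi_k^*$ has no zeros in the closed unit disk. For $z=e^{i\theta}$ we have
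\[
B_k(\theta):=z\Phi_k/\Phi_k^*=e^{i(k+1)\theta-2i\im\log\Phi_k^*},
\]
\[
\log\Phi_{k+1}^*=\log\Phi_k^*+\log(1-\alpha_kB_k),\qquad\log P_{k+1}=\log\Phi_k^*+\log(1-\eta B_k).
\]
Put $Y_k(\theta)=\re(\sigma\log\Phi_k^*(e^{i\theta}))$. For $k\geq1$,
\begin{equation}\label{eq:reg}
Y_k\ge\max Y_k-1\quad\text{on some arc of length }1/k.
\end{equation}
For $\sigma=1$ this follows from Bernstein's inequality. For $\sigma=-i$ it follows from $Y_k'\le k/2$, which holds because $\frac{d}{d\theta}\im\log(1-we^{i\theta})\le\frac12$ for $|w|<1$.

Inside the disk, $\log\Phi_k^*$ converges almost surely to a Gaussian analytic function, whose boundary values realize $X$ on our probability space \cite[Proposition 2]{LN}. We use the following known results.

\begin{theorem}\label{th:quoted}
For $0<\gamma<\gamma_c$, the measures $\frac{e^{\gamma Y_k}}{\E e^{\gamma Y_k}}\frac{d\theta}{2\pi}$ converge weakly to $\mu_\gamma$ almost surely {\rm\cite[Theorem 2]{LN}}. The mass $\mu_\gamma(\T)$ has the law of $\mathbf e^{-\gamma^2/\gamma_c^2}/\Gamma(1-\gamma^2/\gamma_c^2)$ {\rm\cite[Theorem 1.1]{R}}. The limit \eqref{eq:crit} exists in probability and is a constant multiple of the critical chaos of $X$ {\rm\cite{APS,Pow}}. In particular, $\mu'(\T)$ has the law of $1/\mathbf e$.
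\end{theorem}

By rotation invariance, these measures almost surely give no mass to a given point. The limits therefore hold against all test functions.

For fixed $\theta$, the variables $(\alpha_jB_j(\theta))_{j\ge k}$ are independent of $\F_k$ and have the law of $(\alpha_j)_{j\ge k}$. The binomial series and Gauss's summation formula give, with $x=1+\beta(k+1)/2$,
\begin{equation}\label{eq:mom}
\E e^{\lambda\re(\sigma\log(1-\alpha_k))}=\frac{\Gamma(x)\Gamma(x+\lambda\re\sigma)}{\Gamma(x+\lambda\sigma/2)\Gamma(x+\lambda\bar\sigma/2)}=\exp\Big(\frac{\lambda^2}{2\beta k}+O(k^{-2})\Big).
\end{equation}
The expansion holds as $k\to\infty$, locally uniformly in complex $\lambda$. Hence $\E e^{\lambda Y_k}\sim K(\lambda)k^{\lambda^2/2\beta}$ for $\lambda\geq0$, with $K$ continuous and positive. For each $p$, the $L^p$ norm of $\alpha_k$ is $O(k^{-1/2})$, and $\E|1-\alpha_k|^{-p}$ is bounded for large $k$. This justifies the Taylor expansions in $\alpha_k$ made below.

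\begin{definition}
For real $t\ge0$ let $k(t)=\lfloor e^t\rfloor$, $\E_t=\E[\,\cdot\,|\F_{k(t)}]$ and $a_t=\frac32\log(1+t)$. Define functions of $\theta$ by
\[
W_t=\frac{e^{\gamma_cY_{k(t)}}}{\E e^{\gamma_cY_{k(t)}}},\qquad V_t=t-\log W_t,\qquad U_t=V_t-a_t,\qquad Z_t=e^{t-U_t}=(1+t)^{3/2}W_t.
\]
Let $\Q$ be the probability measure with density $W_t(0)$ on $\F_{k(t)}$. Under $\Q$ we write $V_t$ for $V_t(0)$.
\end{definition}

Thus $-U_t$ is the height of the field relative to the expected position of its maximum. For any $\theta$ and $t<t'$, if we weight the conditional law given $\F_{k(t)}$ by $W_{t'}(\theta)/W_t(\theta)$, the increments of $V(\theta)$ on $[t,t']$ acquire their $\Q$-law. Under $\Q$ the increments are independent. By \eqref{eq:mom}, $V_{t+1}-V_t$ has mean $O(e^{-t})$ and variance $2+O(e^{-t})$, and
\begin{equation}\label{eq:mgf}
\E_\Q e^{\lambda V_t}\le Ce^{\lambda^2t},\qquad\E_\Q e^{\lambda(V_{t'}-V_t)}\le Ce^{\lambda^2(t'-t)}\qquad(|\lambda|\le1).
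\end{equation}

\begin{lemma}\label{le:ballot}
Let $t\geq 0$ and $S_i=V_{t+i}-V_t$. For integers $s\ge1$, and for $v\in\R$ and $x,y\ge0$,
\begin{gather}
\Q(S_s\in[v,v+1])\le Cs^{-1/2},\label{eq:local}\\
\Q\Big(\min_{i\le s}S_i\ge-x,\ x+S_s\in[y,y+1]\Big)\le C(1+x)(1+y)s^{-3/2}.\label{eq:ballot}
\end{gather}
\end{lemma}

\begin{definition}
Given $T\ge0$ and $A\ge1$, put $\mathbb S_T=\{T,T-1,\dots\}\cap[0,\infty)$ and $\ell_T(t)=\log(2+\min(t,T-t))$. For $t\in\mathbb S_T$, let
\[
\G_t=\G_t(T,A)=\big\{U_s(\theta)\ge-A-4\ell_T(s)\ \text{ for all }\theta\text{ and all }s\in\mathbb S_T\cap[0,t]\big\}.
\]
For a random variable $F$ we write $\|F\|=\E[|F|\one_{\G_T}]$.
\end{definition}

\begin{proposition}\label{pr:barrier}
Uniformly in $T\geq0$, $A\ge1$, $t\in\mathbb S_T$, $\theta\in\T$ and $y\ge0$,
\begin{gather}
\Prob(\G_T^{\mathsf c})\le Ce^{-A/2},\label{eq:G}\\
\E\big[\one_{\G_t}Z_t(\theta)\one\{U_t(\theta)\le y\}\big]\le C(A+\ell_T(t)+y)^5.\label{eq:first}
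\end{gather}
\end{proposition}

By \eqref{eq:G}, a family of variables is tight if its norm $\|\cdot\|$ is bounded for each fixed $A$. It tends to zero in probability if this norm tends to zero for each fixed $A$. Except in Section \ref{sec:barrier}, constants in bounds on $\|\cdot\|$ or on $\G_t$ may depend on $A$. The next proposition is our main estimate.

\begin{proposition}\label{pr:lln}
Let $f$ be a test function.
\begin{enumerate}
\item[(a)] As $T\to\infty$, $\sqrt{\pi T}\int fW_T\to\mu'(f)$ in probability.
\item[(b)] Let $\chi\in C_c^\infty(-1,1)$. For $x\ge2$,
\[
\int f\,\chi(U_T-x)Z_T=\frac{\mu'(f)}{2\sqrt\pi}\int_\R y\chi(y-x)\,dy+R+R',
\]
where $\|R\|\le Cx^{3/5}$ for $T\ge x^5$, and $R'\to0$ in probability as $T\to\infty$ with $x$ fixed.
\end{enumerate}
\end{proposition}

We also need to restart the recursion at an index $m$ from an arbitrary phase.

\begin{definition}
For $m< n$, $\theta\in\T$ and $|w|=1$, define $\xi_k=\xi_k(\theta,w)$ by $\xi_m=0$ and
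\[
\xi_{k+1}=\xi_k+\log(1-\alpha_kb_k),\qquad b_k=we^{i(k-m)\theta-2i\im\xi_k}.
\]
Put $\Delta(\theta,w)=\re\big(\sigma\xi_n+\sigma\log(1-\eta b_n)\big)$.
\end{definition}

Then $X_{n+1}(\theta)=Y_m(\theta)+\Delta(\theta,B_m(\theta))$. Moreover $\Delta\le\re(\sigma\xi_n)+2$, and $\re(\sigma\xi_n)$ has the law of $Y_n(0)-Y_m(0)$. Replacing $\alpha_k$ by $\alpha_kwe^{i(k-m)\theta}$ shows that
\begin{equation}\label{eq:rot}
\text{given $\eta$, the law of $u\mapsto\Delta(\theta+u,w)$ depends only on $\eta we^{i(n-m)\theta}$.}
\end{equation}
In particular, its unconditional law depends on neither $\theta$ nor $w$.

\begin{lemma}\label{le:two}
For large $m$, all $n>m$, all $\theta\neq\theta'$ and all $w,w'$,
\[
\E e^{\gamma_c\re(\sigma\xi_n(\theta,w)+\sigma\xi_n(\theta',w'))}\le C(n/m)^2\max\big(1,(m\,d(\theta,\theta'))^{-2}\big).
\]
\end{lemma}

\begin{lemma}\label{le:micro}
Let $m\to\infty$ and $n/m\to e^r$. Let $c_1,\dots,c_g\in\T$ depend on $m$, with $m\,d(c_a,c_b)\to\infty$ for $a\ne b$. Then the random functions $(x,w)\mapsto\xi_n(c_a+x/m,w)$, $1\le a\le g$, converge jointly in finite dimensional distributions to independent copies of a random function $\xi(x,w)$, whose law depends only on $r$ and $\beta$. The arguments $(x,w)$ may be replaced by convergent sequences. For each $(x,w)$, the variables $\re\xi$ and $\im\xi$ are independent centered Gaussians of variance $r/\beta$.
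\end{lemma}

\section{Proof of Theorem \ref{th:main} assuming the estimates}\label{sec:mainproof}

Let $N=n+1$, let $r$ be a large integer, and put $T=\log n-r$ and $m=k(T)$. We let first $n\to\infty$ and then $r\to\infty$, and all bounds are meant for $r$ large and $n\ge n_0(r)$. We write $F=o_P(\lambda_r)$ if $\lim_r\limsup_n\Prob(|F|>\epsilon\lambda_r)=0$ for every $\epsilon>0$.

\subsection{The critical exponent}

\begin{proof}[Proof of Theorem {\rm\ref{th:main}(i)}]
We have $e^{\gamma_cX_N}/\E e^{\gamma_cX_N}=W_T\Xi$, where $\Xi(\theta)=e^{\gamma_c\Delta(\theta,B_m(\theta))}/\E e^{\gamma_c\Delta}$. Condition on the $\sigma$-field $\cH$ generated by $\F_m$ and $\eta$. Each conditional moment of $\Xi(\theta)$ is bounded in terms of $r$ only.

By \eqref{eq:rot} and Lemma \ref{le:micro}, every subsequential limit of the conditional law of $\Delta(\theta,B_m(\theta))$ is the law of $\re(\sigma\xi+\sigma\log(1-w'e^{-2i\im\xi}))$ for some $|w'|=1$. Weighting the Gaussian $\xi$ by $e^{\gamma_c\re(\sigma\xi)}$ only shifts its mean. Under the weighted law, $\im\xi$ modulo $\pi$ therefore tends to the uniform distribution in total variation as $r\to\infty$. It follows that $\sup_\theta|\E[\Xi(\theta)|\cH]-1|\to0$ in our iterated limit. By Proposition \ref{pr:lln}(a), for continuous $f$,
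\[
\E\Big[\sqrt{\pi T}\int fW_T\Xi\,\Big|\,\cH\Big]=\mu'(f)+o_P(1).
\]

Now fix $r$. By Lemma \ref{le:micro} and compactness, the conditional covariance of $\Xi(\theta)$ and $\Xi(\theta')$ tends to zero uniformly over $d(\theta,\theta')\ge\sqrt T/m$. On $\G_T$ we have $W_T\le CmT^{-3/2}$. So on $\G_T$ the conditional variance of $\sqrt T\int fW_T\Xi$ is at most
\[
C_r\int W_T+o(1)\Big(\sqrt T\int W_T\Big)^2,
\]
which tends to zero in probability. Since $T\sim\log N$, the claim follows.
\end{proof}

\subsection{Supercritical exponents}

We first treat bounded functions of the field.

\begin{proposition}\label{pr:poisson}
Let $\phi:\R\to[0,\infty)$ be bounded, Lipschitz, nondecreasing, and zero near $-\infty$. There is $\Lambda(\phi)\in[0,\infty)$ with the following property. For every step function $h$ and every event $\mathcal E$ determined by $(\alpha_k)$, the variables $\Sigma_N=N\int\phi(X_N-\mN+h)$ satisfy
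\[
\lim_{N\to\infty}\E\big[e^{-\Sigma_N};\mathcal E\big]=\E\big[e^{-\Lambda(\phi)\mu'(e^{\gamma_ch})};\mathcal E\big].
\]
\end{proposition}

By the asymptotics of $\E e^{\gamma_cY_m}$,
\begin{equation}\label{eq:center}
\gamma_c(Y_m-\mN)=\kappa-U_T-2r,
\end{equation}
where $\kappa=\kappa_{n,r}$ is deterministic and converges to $\log K(\gamma_c)$ as $n\to\infty$. The same computation with $r=0$ gives
\begin{equation}\label{eq:upper}
\gamma_c(X_N-\mN)\le C-U_{\log n}.
\end{equation}
Thus $\Sigma_N\le C\int Z_{\log n}\one\{U_{\log n}\le C\}$, and $\Sigma_N$ is tight by Proposition \ref{pr:barrier}.

\begin{definition}
Let $\nu=\min(1,\gamma_c)$, $\delta=r^{-6/\nu}$ and $J=\lfloor m/\delta\rfloor$. Divide $\T$ into $J$ equal arcs $I_j$, and let $I_j'$ be the concentric arc shortened by the factor $1-1/r$. Let $\theta_j$ be uniform on $I_j$, independently of each other and of everything else. Let $\cH$ now be generated by $\F_m$, $\eta$ and the $\theta_j$. Put
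\begin{gather*}
\phi_x(v)=\phi\big(v+(\kappa-x-2r)/\gamma_c\big),\qquad x_j=U_T(\theta_j)-\gamma_ch(\theta_j),\\
\zeta_j=N\int_{I_j'}\phi_{x_j}\big(\Delta(\theta,B_m(\theta_j))\big)\frac{d\theta}{2\pi},\qquad q_j=\E[1-e^{-\zeta_j}|\cH].
\end{gather*}
Finally let $x_*=r^{1/20}$ and $\J=\{j:x_*\le x_j\le r\}$.
\end{definition}

In words, $\zeta_j$ is the contribution of $I_j'$ to $\Sigma_N$ when the data at index $m$ are frozen at $\theta_j$.

We record three estimates. With $S_r=V_{T+r}-V_T$, we have $\gamma_c(Y_n-Y_m)=2r-S_r+O(1)$. Changing measure and using \eqref{eq:local} and \eqref{eq:mgf},
\begin{equation}\label{eq:one}
\E[\phi_x(\Delta(\theta,w))|\eta]\le C\,\E_\Q[e^{S_r-r};S_r\le C-x]\le Ce^{-r-x}\varepsilon(x),
\end{equation}
where $\varepsilon(x)=\min(r^{-1/2},e^{r/4-x/2})$. In particular, $q_j\le\E[\zeta_j|\cH]\le C\delta e^{-x_j}\varepsilon(x_j)$. Next, for an $\F_m$-measurable function $F\ge0$,
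\begin{equation}\label{eq:avg}
\E\Big[\delta\sum_jF(\theta_j)e^{-x_j}\,\Big|\,\F_m\Big]=\delta Je^{-T}\int Fe^{\gamma_ch}Z_T,\qquad\text{and}\quad\delta Je^{-T}\to1.
\end{equation}
With \eqref{eq:first}, this gives
\begin{equation}\label{eq:count}
\Big\|\delta\sum_je^{-x_j}\one\{x_j\le y\}\Big\|\le C(1+y)^5\qquad(y\geq0).
\end{equation}
Lastly, put $\lambda=\gamma_c(1+1/r)$. Then $\E e^{\lambda\Delta}\le Ce^r$ by \eqref{eq:mom}, so \eqref{eq:center} and \eqref{eq:first} give, for every $\theta$,
\begin{equation}\label{eq:lambda}
\big\|Ne^{\lambda(Y_m(\theta)-\mN)}\big\|\,\E e^{\lambda\Delta}\le C\big\|e^{-U_T(\theta)/r}Z_T(\theta)\big\|\le Cr^5.
\end{equation}

\begin{lemma}\label{le:freeze}
We have $\Sigma_N=\sum_{j\in\J}\zeta_j+o_P(1)$.
\end{lemma}

\begin{proof}
The measure $N\phi(X_N-\mN+\max h)\frac{d\theta}{2\pi}$ has a rotation invariant law and a tight total mass. The expected fraction of its mass outside $\bigcup I_j'$ is thus at most $1/r$, and we may restrict $\Sigma_N$ to $\bigcup I_j'$. By \eqref{eq:one} and $\E e^{-U_T(\theta)}\to0$, we may also ignore the boundedly many arcs on which $h$ is not constant. We now show that freezing causes an error of norm at most $C\delta^\nu r^5=C/r$.

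\emph{The case $\sigma=1$.} The recursion \eqref{eq:szego} is linear. So there are functions $\mathsf a,\mathsf b$, independent of $\F_m$, with
\[
e^{\Delta(\theta,w)}=|\mathsf a(\theta)+\mathsf b(\theta)w|,\qquad|P_N(e^{i\theta})|=|\mathsf a(\theta)\Phi_m^*(e^{i\theta})+\mathsf b(\theta)e^{i\theta}\Phi_m(e^{i\theta})|.
\]
Taking $w=\pm1$ shows that $\E(|\mathsf a|+|\mathsf b|)^\lambda\le C\,\E e^{\lambda\Delta}$. Freezing replaces $\Phi_m^*$ and $z\Phi_m=z^{m+1}\overline{\Phi_m^*}$ by their values at $z=e^{i\theta_j}$. Let $\Phi^\sharp(\theta)$ be the maximum of $|\Phi_m^*|$ on the disk of radius $1/m$ about $e^{i\theta}$. By Cauchy's estimate, freezing changes $|P_N(e^{i\theta})|$ by at most $C\delta(|\mathsf a|+|\mathsf b|)\Phi^\sharp(\theta)$. Both the old and the new value are at most $(|\mathsf a|+|\mathsf b|)\Phi^\sharp(\theta)$. Since $\phi$ is bounded, Lipschitz and zero near $-\infty$,
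\[
|\phi(\log y)-\phi(\log y')|\le C|y-y'|^\nu\max(y,y')^{\lambda-\nu}.
\]
The conditional expectation of the error given $\F_m$ is therefore at most
\[
C\delta^\nu Ne^{-\lambda\mN}\,\E e^{\lambda\Delta}\int(\Phi^\sharp)^\lambda.
\]
By subharmonicity, $\Phi^\sharp(\theta)^\lambda$ is at most $C$ times the average of $|\Phi_m^*|^\lambda$ over the disk of radius $2/m$ about $e^{i\theta}$. The mean of $|\Phi_m^*|^\lambda$ over $|z|=\rho$ is at most $\max(1,\rho)^{m\lambda}$ times its mean over $|z|=1$. Hence $\int(\Phi^\sharp)^\lambda\le C\int e^{\lambda Y_m}$, and \eqref{eq:lambda} gives the claimed bound.

\emph{The case $\sigma=-i$.} Put $\Theta_\theta(y)=y+\Delta(\theta,e^{i(m+1)\theta-2iy})$. This is a composition of maps $y\mapsto y+\im\log(1-we^{-2iy})$ with $|w|\le1$, so it is nondecreasing. For $\theta\in I_j=[u_j,u_{j+1}]$ we have $X_N(\theta)=\Theta_\theta(Y_m(\theta))$. The frozen value is $\Theta_\theta(Y_m(\theta_j)+\epsilon)-\epsilon$, where $\epsilon=(m+1)(\theta-\theta_j)/2=O(\delta)$. Since $Y_m'\le m/2$, both values lie between
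\[
\Theta_\theta(Y_m(u_{j+1})-C\delta)-C\delta\qquad\text{and}\qquad\Theta_\theta(Y_m(u_j)+C\delta)+C\delta.
\]
Fix a value $h_0$ of $h$ and put $\psi(y)=\E\phi(y+\Delta-\mN+h_0)$. Given $\F_m$, the expected error from the arcs where $h=h_0$ is at most
\[
\frac NJ\sum_{j=1}^J\big[\psi(Y_m(u_j)+2C\delta)-\psi(Y_m(u_{j+1})-2C\delta)\big],
\]
all terms being nonnegative. Shift the index cyclically in the second term, and use
\[
\psi(y+2C\delta)-\psi(y-2C\delta)\le C'\delta e^{\lambda(y-\mN)}\E e^{\lambda\Delta}.
\]
By \eqref{eq:lambda}, the error has norm at most $C\delta r^5$.

We have shown that $\Sigma_N=\sum_j\zeta_j+o_P(1)$. By \eqref{eq:one} and \eqref{eq:count}, the terms with $x_j<x_*$ have total norm at most $Cr^{-1/2}x_*^5=Cr^{-1/4}$. Those with $x_j>r$ have total norm at most $C\sum_{y\ge r}y^5e^{-y/4}$.
\end{proof}

By \eqref{eq:rot}, the average of $q_j$ over $\eta$ equals $q(x_j)$, where $q$ is a deterministic nonincreasing function depending on neither $j$ nor $h$. Put $\bar q(x)=\delta^{-1}e^xq(x)$. Then
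\begin{equation}\label{eq:qbar}
\bar q(x)\le C\varepsilon(x),\qquad\bar q(x)\le e^{x-x'}\bar q(x')\quad(x'\le x).
\end{equation}
For fixed $r$ the $\zeta_j$ are bounded. Given $x_j=x$, their moments converge as $n\to\infty$, by Lemma \ref{le:micro} and dominated convergence. So $q(x)$ converges, and we may define
\[
\Lambda_r=\lim_{n\to\infty}\frac1{2\sqrt\pi}\int_{x_*}^rx\bar q(x)\,dx.
\]

\begin{lemma}\label{le:intensity}
We have $\sum_{j\in\J}|q_j-q(x_j)|=o_P(1)$ and $\sum_{j\in\J}q_j=\Lambda_r\mu'(e^{\gamma_ch})+o_P(1+\Lambda_r)$.
\end{lemma}

\begin{proof}
By \eqref{eq:rot}, changing $\eta$ has the same effect on the conditional law of $\zeta_j$ as translating $I_j'$ by at most $\pi/(n-m)$. So \eqref{eq:one} gives $|q_j-q(x_j)|\le Ce^{-r-x_j}$, and the first claim follows from \eqref{eq:count}.

Given $\F_m$, the sum $\sum_{j\in\J}q(x_j)$ has independent terms bounded by $Ce^{-x_*}$. Its conditional variance is thus at most $Ce^{-x_*}$ times its conditional mean, and it suffices to study the mean. By \eqref{eq:avg}, it is enough to show, for each arc $I$ on which $h$ equals a constant $h_0$, that
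\begin{equation}\label{eq:mean}
\int\one_I\,(\bar q\one_{[x_*,r]})(U_T-\gamma_ch_0)\,Z_T=\Lambda_r\mu'(I)+o_P(1+\Lambda_r).
\end{equation}
Fix a small $\epsilon>0$ and a nonnegative $\chi\in C_c^\infty(-\epsilon,\epsilon)$ with $\sum_{y\in\epsilon\Z}\chi(\cdot-y)=1$, so that $\int_\R\chi=\epsilon$. By \eqref{eq:qbar},
\[
e^{-2\epsilon}\sum_{x_*+\epsilon\le y\le r-\epsilon}\bar q(y+\epsilon)\chi(\cdot-y)\le\bar q\one_{[x_*,r]}\le e^{2\epsilon}\sum_{x_*-\epsilon\le y\le r+\epsilon}\bar q(y-\epsilon)\chi(\cdot-y),
\]
with sums over $y\in\epsilon\Z$. Again by \eqref{eq:qbar}, both sums $\sum_y\epsilon y\,\bar q(y\pm\epsilon)$ equal $(1+O(\epsilon))2\sqrt\pi\Lambda_r+o(1)$. Here the end terms are negligible because $x\varepsilon(x)\to0$ for $x$ within distance $1$ of $x_*$ or of $r$. Now apply Proposition \ref{pr:lln}(b) to each of the finitely many terms. The errors $R$ contribute a norm of at most $C_\epsilon x_*^{-2/5}(1+\Lambda_r)$. As $\epsilon$ is arbitrary, \eqref{eq:mean} follows.
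\end{proof}

Put $L_u=\log^2(r+u)$. Call $\theta$ \emph{good} if $U_{T-u}(\theta)\ge L_u$ for all integers $0\le u\le T/2$. Let $\J'=\{j\in\J:\theta_j\text{ is good}\}$ and
\[
\Pi=\sum_{j,j'\in\J'}e^{-x_j-x_{j'}}\one\{d(\theta_j,\theta_{j'})\le e^{-3T/4}\},
\]
where the diagonal terms are included.

\begin{lemma}\label{le:good}
We have $\sum_{j\in\J\setminus\J'}q_j=o_P(1+\Lambda_r)$ and $r^2\Pi=o_P(1)$.
\end{lemma}

\begin{proof}
We claim that for $x_*/2\le y\le2r$,
\begin{equation}\label{eq:bad}
\big\|Z_T(\theta)\one\{\theta\text{ is not good},\ U_T(\theta)\in[y,y+1]\}\big\|\le Cy^{3/5}.
\end{equation}
Let $u$ be the smallest index with $U_{T-u}(\theta)<L_u$. Then $u\ge1$, since $y>L_0$. Condition at time $T-u$ and change measure, noting that $Z_T\le CZ_{T-u}W_T/W_{T-u}$. On $\G_{T-u}$, the walk $S_i=V_{T-u+i}-V_{T-u}$ must stay above $-L_u$ and end in a given unit interval contained in $[y-L_u,y+CL_u]$. If $u\le y$, then $S_u\ge y/2$, which by \eqref{eq:mgf} has $\Q$-probability at most $Ce^{-y/16}$. If $u>y$, then \eqref{eq:ballot} bounds the probability by $CL_u^2yu^{-3/2}$. By \eqref{eq:first}, the mass at time $T-u$ contributes a factor of at most $CL_u^5$. Summing over $u$ gives at most $Cy^{1/2}\log^{14}r$, which proves \eqref{eq:bad}.

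By \eqref{eq:avg}, \eqref{eq:bad} and \eqref{eq:qbar}, the norm of $\sum_{j\in\J\setminus\J'}q(x_j)$ is at most $Cx_*^{-2/5}(1+\Lambda_r)$. With Lemma \ref{le:intensity}, this proves the first claim.

The diagonal part of $\Pi$ has norm at most $Ce^{-x_*}\delta^{-1}r^5$, by \eqref{eq:count}. After averaging over the $\theta_j$, the rest is at most $C\delta^{-2}$ times the integral of $Z_T(\theta)Z_T(\theta')$ over pairs of good points with $d=d(\theta,\theta')\le e^{-3T/4}$. Split this region into the sets $e^{u-1-T}<d\le e^{u-T}$ for $1\le u\le T/4+1$, and the set $d\le e^{-T}$, to which we assign $u=0$. On the $u$th set, Lemma \ref{le:two} gives
\[
\E_{T-u}[Z_T(\theta)Z_T(\theta')]\le CZ_{T-u}(\theta)Z_{T-u}(\theta')\le C\big(Z_{T-u}(\theta)^2+Z_{T-u}(\theta')^2\big).
\]
Keep only the conditions $U_{T-u}(\theta),U_{T-u}(\theta')\ge L_u$, and recall that $e^{u-T}Z_{T-u}=e^{-U_{T-u}}$. The norm of the integral over the $u$th set is then at most
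\[
C\,\E\Big[\one_{\G_{T-u}}\int e^{-U_{T-u}}Z_{T-u}\one\{U_{T-u}\ge L_u\}\Big]\le CL_u^5e^{-L_u}.
\]
The sum of these bounds over $u$ decays faster than any power of $r$, and hence so does $\|\Pi\|$.
\end{proof}

\begin{lemma}\label{le:indep}
We have $\E\big[\exp(-\sum_{j\in\J'}\zeta_j)\,\big|\,\cH\big]=\exp(-\sum_{j\in\J'}q_j)+o_P(1)$.
\end{lemma}

\begin{proof}
Distinct arcs $I_j'$ are at distance at least $c\delta/(rm)$, and $\phi_x(\Delta)\le Ce^{-x-2r}e^{\gamma_c\re(\sigma\xi_n)}$. Thus Lemma \ref{le:two} gives
\begin{equation}\label{eq:pair}
\E[\zeta_j\zeta_{j'}|\cH]\le Cr^2e^{-x_j-x_{j'}}\qquad(j\ne j').
\end{equation}
Fix $r$. By \eqref{eq:count}, $|\J'|$ is tight as $n\to\infty$. By Lemma \ref{le:good} it therefore suffices to show that the two expressions in the statement differ by at most $Cr^2\Pi+o(1)$. We must show this along any deterministic sequence of values of the data $\J'$, $\eta$, $(\theta_j,x_j,B_m(\theta_j))_{j\in\J'}$ with $|\J'|$ bounded.

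Pass to a subsequence along which $|\J'|$ is constant and the indices split into groups as follows. Arcs in one group lie within $O(1/m)$ of a point $c_a$, and $m\,d(c_a,c_b)\to\infty$ for distinct groups. We may also assume that $m(\theta_j-c_a)$, the correspondingly rescaled endpoints of the $I_j'$, and $x_j$, $B_m(\theta_j)$ and $\eta e^{i(n-m)c_a}$ all converge. The integrand in $\zeta_j$ is a bounded function of $\xi_n$, and in the limit it is continuous outside a null set. By Lemma \ref{le:micro} and dominated convergence, all joint moments of the bounded variables $\zeta_j$ converge, and the limits factor over the groups. Hence
\[
\E\Big[e^{-\sum_{j\in\J'}\zeta_j}\Big|\cH\Big]=\prod_G(1-q_G)+o(1),\qquad q_G=\E\big[1-e^{-\sum_{j\in G}\zeta_j}\big|\cH\big],
\]
where $G$ runs over the groups. Inclusion--exclusion gives $0\le\sum_{j\in G}q_j-q_G\le\sum_{j\ne j'\in G}\E[\zeta_j\zeta_{j'}|\cH]$. By \eqref{eq:pair} and $q_j\le Ce^{-x_j}$,
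\[
\big|1-q_G-e^{-\sum_{j\in G}q_j}\big|\le Cr^2\sum_{j,j'\in G}e^{-x_j-x_{j'}}.
\]
The groups eventually have diameter less than $e^{-3T/4}$, so these bounds sum to at most $Cr^2\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{pr:poisson}}]
By Lemmas \ref{le:intensity}--\ref{le:indep},
\[
\E\Big[e^{-\sum_{j\in\J'}\zeta_j}\Big|\cH\Big]=\exp\big(-\Lambda_r\mu'(e^{\gamma_ch})+o_P(1+\Lambda_r)\big)+o_P(1).
\]
Suppose that $\Lambda_r\to\infty$ along a subsequence. Since $\mu'(\T)>0$ almost surely, Lemma \ref{le:freeze} would give $\E e^{-\Sigma_N}\to0$, contradicting tightness. So $\Lambda_r$ is bounded. Replacing $\J'$ by $\J$ changes the left side by at most $\sum_{j\in\J\setminus\J'}q_j$, which is now $o_P(1)$. Hence for $\mathcal E\in\bigcup_k\F_k$,
\[
\lim_{r\to\infty}\limsup_{N\to\infty}\big|\E[e^{-\Sigma_N};\mathcal E]-\E[e^{-\Lambda_r\mu'(e^{\gamma_ch})};\mathcal E]\big|=0.
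\]
Take for $\Lambda(\phi)$ any limit point of $\Lambda_r$; it does not depend on $h$ or $\mathcal E$. General events $\mathcal E$ follow by approximation.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{th:main}(ii)}]
Write $U=U_{\log n}$ and $Z=Z_{\log n}$, take norms with respect to the terminal time $\log n$, and put $p=\gamma/\gamma_c>1$. By \eqref{eq:upper}, $M_{N,\gamma}(\T)\le C\int e^{-(p-1)U}Z$, which is tight by Proposition \ref{pr:barrier}.

Let $f$ be a positive step function. Apply Proposition \ref{pr:poisson} with $h=\gamma^{-1}\log f$ and $\phi_L(v)=\min((e^{\gamma v}-1/L)_+,L)$. On the barrier event, $X_N-\mN$ is bounded above. So for $L$ large in terms of $A$,
\[
\|M_{N,\gamma}(f)-\Sigma_N\|\le C\Big\|\int\min\big(e^{-(p-1)U},e^U/L\big)Z\Big\|.
\]
By \eqref{eq:first}, this tends to zero as $L\to\infty$, uniformly in $N$. The numbers $\Lambda(\phi_L)$ are nondecreasing in $L$, and they are bounded because $M_{N,\gamma}(\T)$ is tight. Calling their limit $c_\gamma$, we obtain
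\[
\E[e^{-M_{N,\gamma}(f)};\mathcal E]\to\E[e^{-c_\gamma\mu'(f^{\gamma_c/\gamma})};\mathcal E].
\]
Uniform approximation and tightness extend this to continuous $f\ge0$. This gives the convergence in law, jointly with $X$.

It remains to show that $c_\gamma>0$. Let $\mathcal A=\{\theta:|U(\theta)-x|\le1\}$. By Proposition \ref{pr:lln}(b), we can fix $x$ so large that $\Prob(N\int\one_{\mathcal A}\ge1)\ge1/2$ for all large $N$. Given $\F_n$, for each $\theta$ we have $\re(\sigma\log(1-\eta B_n(\theta)))\ge0$ with probability at least $1/2$. So with conditional probability at least $1/3$, this inequality holds on at least a quarter of $\mathcal A$. On that part of $\mathcal A$ we have $X_N-\mN\ge-C_x$. Thus $M_{N,\gamma}(\T)$ does not tend to zero in probability, and $c_\gamma>0$.
\end{proof}

\section{Barrier estimates}\label{sec:barrier}

Call a walk $S$ with $S_0=0$ \emph{admissible} if its increments $\omega_i$ are independent and satisfy $\operatorname{Var}\omega_i\ge c$, $\E e^{c|\omega_i|}\le C$ and $\sum_i|\E\omega_i|\le C$. This class is closed under time reversal, change of sign, and restriction to a block of increments. Under $\Q$ it contains the walks of Lemma \ref{le:ballot}. It also contains the walk $0,V_t,V_{t+1},\dots$ for $t\in[0,1)$. We prove Lemma \ref{le:ballot} for all admissible walks.

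\begin{proof}[Proof of Lemma {\rm\ref{le:ballot}}]
The bound \eqref{eq:local} follows from the Berry--Esseen theorem. We next show that
\begin{equation}\label{eq:flat}
\Prob\Big(\min_{i\le s}S_i\ge-x\Big)\le C(1+x)s^{-1/2}.
\end{equation}
After increasing $x$ by a constant, we may assume that the increments are centered. Let $\tau$ be the first time at which $x+S<0$. Whenever $x+S_i\le u+1$, the Berry--Esseen theorem shows that $x+S$ is negative $C(1+u)^2$ steps later with conditional probability at least $1/3$. So the expected number of visits of $x+S$ to $[u,u+1]$ before $\tau$ is at most $C(1+u)^2$. Therefore
\[
\E[|x+S_\tau|;\tau\le s]\le C\sum_{u\ge0}e^{-cu}(1+u)^2\le C.
\]
Optional stopping gives $\E[x+S_s;\tau>s]\le x+C$. By Harris's inequality, the left side is at least $\E[(S_s)_+]\,\Prob(\tau>s)\ge c\sqrt s\,\Prob(\tau>s)$. This proves \eqref{eq:flat}.

For \eqref{eq:ballot}, cut the increments into three blocks of nearly equal length. The first block must stay above $-x$. The reversed walk $S_{s-i}-S_s$, run over the last block, must stay above $-y-1$. Given these two blocks, the sum of the middle block must lie in a given unit interval. Multiply the bounds from \eqref{eq:flat} and \eqref{eq:local}.
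\end{proof}

We also need a curved barrier. For admissible walks,
\begin{equation}\label{eq:curved}
\Prob\big(S_i\ge-x-4\log(2+i)\text{ for all }i\le s\big)\le C(1+x)^2s^{-1/2}.
\end{equation}
Indeed, on this event the minimum of the walk is attained at some time $i$ and lies in $(-y-1,-y]$ for an integer $0\le y\le x+4\log(2+i)$. By \eqref{eq:ballot} and \eqref{eq:flat}, a given pair $(i,y)$ occurs with probability at most $C(1+y)(1+i)^{-3/2}(1+s-i)^{-1/2}$. Summing over $y$ and $i$ gives \eqref{eq:curved}.

\begin{proof}[Proof of Proposition {\rm\ref{pr:barrier}}]
For $t=T$, the left side of \eqref{eq:first} is at most
\[
(1+T)^{3/2}\,\Q\big(U_s\ge-A-4\ell_T(s)\text{ for all }s\in\mathbb S_T,\ U_T\le y\big).
\]
Split the range of $U_T$ into at most $C(A+y)$ unit intervals, and cut the walk into three blocks as before. In the first block, $V_s\ge-A-4\log(2+s)$. In the last block, $V_{T-i}-V_T\ge-A-y-C-4\log(2+i)$, because $a_T-a_{T-i}\le C$ there. So \eqref{eq:curved} and \eqref{eq:local} give \eqref{eq:first} for $t=T$. For $s\le t\le T$ we have $\ell_T(s)\le\ell_t(s)+\ell_T(t)$. Hence $\G_t(T,A)\subset\G_t(t,A+4\ell_T(t))$, and the general case follows.

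To prove \eqref{eq:G}, fix $T_0$ and let
\[
D=\sup_{t\le T_0}\sup_{y\ge0}e^{y/2}\,\Prob(\min U_t\le-y).
\]
This is finite, since $Y_k\le2k$. For $T\le T_0$, a union bound gives
\begin{equation}\label{eq:union}
\Prob(\G_T(T,A)^{\mathsf c})\le De^{-A/2}\sum_{t\in\mathbb S_T}e^{-2\ell_T(t)}\le CDe^{-A/2}.
\end{equation}
If $\min U_T\le-y$ with $y\geq1$, then \eqref{eq:reg} gives $\int Z_T\one\{U_T\le\gamma_c\}\ge ce^y$. Apply \eqref{eq:union} and \eqref{eq:first} with $A=2y$, together with Markov's inequality. We get
\[
e^{y/2}\,\Prob(\min U_T\le-y)\le CDe^{-y/2}+Cy^5e^{-y/2}.
\]
For $y$ larger than a constant $y_0$, the right side is at most $D/2+C$. For $y\le y_0$, the left side is at most $e^{y_0/2}$. Hence $D\le C$ independently of $T_0$, and \eqref{eq:union} becomes \eqref{eq:G}.
\end{proof}

\section{A variance bound from Bessel's inequality}\label{sec:bessel}

The next lemma says that the increments of the field between the indices $K$ and $3K$ fluctuate no more than if they were independent on arcs of length $1/K$.

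\begin{lemma}\label{le:bessel}
Let $K$ be large and $K<K'\le3K$. Let $g(\theta,y)$ and $H(\theta)$ be $\F_K$-measurable, with $g$ real and twice continuously differentiable in $y$. Suppose that $|\partial_y^ig(\theta,y)|\le H(\theta)e^{2\gamma_c|y|}$ for $i\le2$. Then
\[
\operatorname{Var}\Big(\int g\big(\theta,Y_{K'}(\theta)-Y_K(\theta)\big)\frac{d\theta}{2\pi}\,\Big|\,\F_K\Big)\le\frac CK\int H^2.
\]
\end{lemma}

\begin{proof}
Condition on $\F_K$ throughout, and write $[v]=(\E\int|v|^2)^{1/2}$. Put $y_k=Y_k-Y_K$. For fixed $\theta$, its exponential moments of any given order are bounded for $K\le k\le K'$. So the functions
\[
u_k(\theta,y)=\E g\big(\theta,y+y_{K'}(\theta)-y_k(\theta)\big)
\]
satisfy the same bounds as $g$, up to a constant. The process $M_k=\int u_k(\theta,y_k(\theta))\frac{d\theta}{2\pi}$ is a martingale whose final value is the integral in the statement. For each $\theta$, the process $g_k(\theta)=\partial_yu_k(\theta,y_k(\theta))$ is also a martingale.

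We have $y_{k+1}-y_k=-\re(\sigma\alpha_kB_k)+O(1/k)$ in every $L^p$. By Taylor's formula, $[g_{k+1}-g_k]\le Ck^{-1/2}[H]$ and $[\partial_yu_{k+1}(\cdot,y_k)-g_k]\le Ck^{-1/2}[H]$. Consequently $M_{k+1}$ equals an $\F_k$-measurable term, minus $\re(\sigma\alpha_k\int B_kg_k)$, plus a remainder of $L^2$ norm at most $C[H]/k$. It therefore suffices to prove that
\begin{equation}\label{eq:bes}
\E\sum_{k=K}^{K'-1}\Big|\int B_kg_k\Big|^2\le C[H]^2.
\end{equation}

Let $\rho_j=(1-|\alpha_j|^2)^{1/2}$, and let $p_k,p_k^*$ be $\Phi_k,\Phi_k^*$ divided by $\rho_0\cdots\rho_{k-1}$. By the Bernstein--Szeg\H{o} theorem \cite[Theorem 1.7.8]{S}, the polynomials $p_0,\dots,p_j$ are orthonormal for the measure $|p_j^*|^{-2}\frac{d\theta}{2\pi}$. Thus for each $j$, and each realization of the coefficients, the functions
\[
e_{k,j}=zp_k/p_j^*,\qquad0\le k\le j,
\]
are orthonormal in $L^2(\frac{d\theta}{2\pi})$. We have $e_{k,k}=B_k$ and $e_{k,j+1}=e_{k,j}\,\rho_j/(1-\alpha_jB_j)$. Since $(g_j)$ is a martingale,
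\[
\E[e_{k,j+1}g_{j+1}|\F_j]=e_{k,j}(g_j+d_j),\qquad d_j=\E\Big[\Big(\frac{\rho_j}{1-\alpha_jB_j}-1\Big)g_{j+1}\,\Big|\,\F_j\Big].
\]
The factor in parentheses has conditional mean $O(1/j)$ and conditional $L^2$ norm $O(j^{-1/2})$. Writing $g_{j+1}=g_j+(g_{j+1}-g_j)$, we find $[d_j]\le C[H]/j$. Telescoping gives
\[
\int B_kg_k=\E\Big[\int e_{k,K'}g_{K'}-\sum_{j=k}^{K'-1}\int e_{k,j}d_j\,\Big|\,\F_k\Big].
\]
Remove the conditioning by Jensen's inequality and use Minkowski's inequality in $j$. Then apply Bessel's inequality to the sum over $k$, for each $j$ separately. The square root of the left side of \eqref{eq:bes} is at most $[g_{K'}]+\sum_{j=K}^{K'-1}[d_j]\le C[H]$.
\end{proof}

Let $\mathsf p_s(v)=(4\pi s)^{-1/2}e^{-v^2/4s}$, and let $\mathsf P$ denote convolution with $\mathsf p_1$. We now show that over one unit of time, the distribution of $V_t$ under $W_t\,d\theta$ nearly follows the heat equation.

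\begin{lemma}\label{le:step}
Let $t$ be large, with $t,t+1\in\mathbb S_T$. Suppose that $|f|\le1$, and that $G\in C^3(\R)$ satisfies $|G^{(i)}(v)|\le e^{|v-a_t|/100}$ for $i\le3$. Then
\[
\Big\|\int fG(V_{t+1})W_{t+1}-\int f\,(\mathsf PG)(V_t)W_t\Big\|\le Ct^{-3/2}e^{\ell_T(t)/20}.
\]
\end{lemma}

\begin{proof}
We have $\E_t[G(V_{t+1})W_{t+1}]=\widetilde G(V_t)W_t$, where $\widetilde G(v)=\E_\Q G(v+V_{t+1}-V_t)$. Under $\Q$, the increment $V_{t+1}-V_t$ has mean $O(e^{-t})$ and variance $2+O(e^{-t})$. It is a sum of $O(e^t)$ independent terms $\omega$, each with $\E_\Q|\omega|^3e^{|\omega|}=O(e^{-3t/2})$. Lindeberg's replacement argument therefore gives $|\widetilde G-\mathsf PG|(v)\le Ce^{-t/2}e^{|v-a_t|/100}$. By \eqref{eq:mgf}, replacing $\widetilde G$ by $\mathsf PG$ costs at most $Ce^{-t/3}$ in $L^1$.

It remains to compare $\int fG(V_{t+1})W_{t+1}$ with its conditional mean. Split $f$ according to the sign of $U_t$, and write $\ell=\ell_T(t)$. On $\G_t$ we have $U_t\ge-A-4\ell$. So on $\G_t$, the part with $U_t\le0$ has conditional $L^1$ norm at most
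\[
Ct^{-3/2}e^{\ell/25}\int Z_t\one\{U_t\le0\}.
\]
To the other part we apply Lemma \ref{le:bessel}, with $K=k(t)$, $K'=k(t+1)$ and $H=CW_te^{U_t/100}\one\{U_t>0\}$. Its conditional variance is at most
\[
Ce^{-t}\int e^{U_t/50}W_t^2\one\{U_t>0\}\le Ct^{-3}\int e^{-U_t/2}Z_t\one\{U_t>0\}.
\]
By \eqref{eq:first}, both integrals have expectation at most $C\ell^5$ on $\G_t$. Since $\G_T\subset\G_t$, the lemma follows.
\end{proof}

\section{The law of large numbers for level sets}\label{sec:lln}

We apply Lemma \ref{le:step} along odd solutions of the heat equation. These are small near the barrier, which is where the errors arise. Up to normalization, the first application is the convergence of the derivative martingale \cite{PZ} together with the identification of its limit \cite{LNPZ}. We give a proof because we need it along all times and with our constants.

\begin{lemma}\label{le:deriv}
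For every test function $f$, $\int fV_tW_t\to\mu'(f)$ in probability as $t\to\infty$. Moreover, $(\log t)\int W_t\to0$ in probability.
\end{lemma}

\begin{proof}
For $0<\epsilon\le1/200$, let $F_t(v)=e^{-\epsilon^2t}\sinh(\epsilon v)/\epsilon$. Then $\mathsf PF_{t+1}=F_t$. The derivatives of $F_{t+1}$ of order at most three are bounded by $Ct^{3/200}e^{|v-a_t|/100}$, uniformly in $\epsilon$. Summing Lemma \ref{le:step}, we obtain for large $t$ and $T\in t+\mathbb N$
\begin{equation}\label{eq:sinh}
\Big\|\int fF_T(V_T)W_T-\int fF_t(V_t)W_t\Big\|\le Ct^{-2/5}.
\end{equation}
Let $T\to\infty$. On $\G_T$ we have $V_T\ge-C$, and $\E\int W_T=1$. So $\int e^{-\epsilon V_T-\epsilon^2T}W_T\to0$ in probability. With $\gamma=(1-\epsilon)\gamma_c$, we also have
\[
e^{\epsilon V_T-\epsilon^2T}W_T=(\varkappa_\epsilon+o(1))\frac{e^{\gamma Y_{k(T)}}}{\E e^{\gamma Y_{k(T)}}},\qquad\varkappa_\epsilon=\frac{K(\gamma)}{K(\gamma_c)^{1-\epsilon}}.
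\]
By Theorem \ref{th:quoted}, $\int fF_T(V_T)W_T\to\varkappa_\epsilon\mu_\gamma(f)/(2\epsilon)$ in probability. Now let $\epsilon\to0$. Then $\varkappa_\epsilon\to1$ and $F_t(v)\to v$. So \eqref{eq:sinh}, \eqref{eq:G} and \eqref{eq:crit} give, for every $u>0$,
\[
\Prob\Big(\Big|\int fV_tW_t-\mu'(f)\Big|>u\Big)\le Ce^{-A/2}+C_At^{-2/5}/u.
\]
This proves the first claim.

On $\G_t(t,A)$ we have $V_t\geq0$ for large $t$. Then, with $y=\log^2t$,
\[
\int W_t\le\frac1y\int V_tW_t+t^{-3/2}\int Z_t\one\{U_t\le y\}.
\]
The second claim now follows from the first and \eqref{eq:first}.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{pr:lln}}]
Let $g$ be smooth and odd, with $g'$ compactly supported, and put $g_s=\mathsf P^sg$. Suppose that $|g_s^{(i)}(v)|\le D_se^{|v|/100}$ for $i\le3$. Let $t_0\in\mathbb S_T\cap[\sqrt T,\sqrt T+1)$ and $s_0=T-t_0$. For $t\in\mathbb S_T\cap[t_0,T)$, apply Lemma \ref{le:step} to $G=g_{T-t-1}(\cdot-a_T)$. Moving the center from $a_T$ to $a_t$ costs a factor $C(T/t)^{3/200}$. Summing separately over $t\le T/2$ and $t>T/2$ gives
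\begin{equation}\label{eq:tele}
\Big\|\int fg(U_T)W_T-\int fg_{s_0}(V_{t_0}-a_T)W_{t_0}\Big\|\le CT^{-1/5}\sup_{s\ge T/2-1}D_s+CT^{-3/2}\sum_{0\le s\le T/2}D_s(2+s)^{1/20}.
\end{equation}
Since $g_{s_0}$ is odd, $g_{s_0}(v)=g_{s_0}'(0)v+O(|v|^3\sup|g_{s_0}'''|)$. Also $\E_\Q|V_{t_0}-a_T|^3=O(T^{3/4})$. By Lemma \ref{le:deriv}, $\int f(V_{t_0}-a_T)W_{t_0}\to\mu'(f)$ in probability. Hence, provided that $\sup|g_{s_0}'''|=O(|\lambda_T|/T)$ and $g_{s_0}'(0)/\lambda_T\to\lambda_\infty$ for some nonzero numbers $\lambda_T$,
\begin{equation}\label{eq:mainterm}
\lambda_T^{-1}\int fg_{s_0}(V_{t_0}-a_T)W_{t_0}\to\lambda_\infty\mu'(f)\quad\text{in probability}.
\end{equation}

(a) Choose $g=1$ on $[1,\infty)$. From $g_s'=g'*\mathsf p_s$ and $g_s(0)=0$, we may take $D_s=C(1+s)^{-1/2}$. So the right side of \eqref{eq:tele} is $O(T^{-7/10})$. Moreover $g_s'(0)\sim(\pi s)^{-1/2}$ and $\sup|g_s'''|=O(s^{-3/2})$. Thus \eqref{eq:mainterm} holds with $\lambda_T=T^{-1/2}$ and $\lambda_\infty=\pi^{-1/2}$. Finally, $\|\int|1-g(U_T)|W_T\|=O(T^{-3/2})$ by \eqref{eq:first}. This proves (a).

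(b) Choose $g(y)=\chi(y-x)-\chi(-y-x)$, so that
\[
g_s(v)=\int_\R\chi(y-x)\big(\mathsf p_s(v-y)-\mathsf p_s(v+y)\big)dy.
\]
The mean value theorem gives $\sup|g_s^{(i)}|\le Cxs^{-1-i/2}$ for $1\le i\le3$ and $s\ge1$. As $g_s(0)=0$, we may take $D_s=Cxs^{-3/2}$. For $s\le x$ we use instead $|g^{(i)}(y)|\le Ce^{(|y|-x)/100}$, which allows $D_s=Ce^{-x/200}$. So $(1+T)^{3/2}$ times the right side of \eqref{eq:tele} is at most $C(xT^{-1/5}+x^{11/20})$. This is at most $Cx^{3/5}$ when $T\ge x^5$. For fixed $x$,
\[
s^{3/2}g_s'(0)=s^{1/2}\int_\R\chi(y-x)\,y\,\mathsf p_s(y)\,dy\to\frac1{2\sqrt\pi}\int_\R y\chi(y-x)\,dy.
\]
Thus \eqref{eq:mainterm} holds with $\lambda_T=(1+T)^{-3/2}$. Finally, the reflected term $\int f\chi(-U_T-x)Z_T$ has bounded norm by \eqref{eq:first}, and we include it in $R$.
\end{proof}

\section{Estimates at two or more points}\label{sec:points}

The two remaining lemmas are variants of known results. Multi-point moment bounds appear in \cite{AN}, and an oscillating correction like the one below is used in \cite{CMNN}. For a single point $c_1$, the diffusion limit in Lemma \ref{le:micro} goes back to \cite{KS}.

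\begin{proof}[Proof of Lemma {\rm\ref{le:two}}]
Let $E_k$ be the exponential in the statement, with $k$ in place of $n$. Let $b_k,b_k'$ be the two phases, and put $R_k=b_k\overline{b_k'}$, $\omega=e^{i(\theta-\theta')}$ and $d=d(\theta,\theta')$. Expand in $\alpha_k$, using rotation invariance and $\gamma_c^2\E|\alpha_k|^2=4/k+O(k^{-2})$. This gives
\begin{gather*}
\E[E_{k+1}|\F_k]=E_k\Big(1+\frac{2+2\re R_k}k+O(k^{-3/2})\Big),\\
\E[E_{k+1}R_{k+1}|\F_k]=E_k\big(\omega R_k+O(1/k)\big).
\end{gather*}
Let $k_1=\max(m,\lceil C_0/d\rceil)$, with $C_0$ a large constant. The first relation gives $\E E_k\le C(k/m)^4$, which suffices if $n\le k_1$. For $k\ge k_1$, the correction
\[
h_k=1+\re\frac{2R_k}{k(1-\omega)}
\]
lies in $[\frac12,\frac32]$. Since $1+\omega/(1-\omega)=1/(1-\omega)$, the two relations combine to give
\[
\E[E_{k+1}h_{k+1}|\F_k]=E_kh_k\Big(1+\frac2k+O\big(k^{-3/2}+k^{-2}d^{-1}\big)\Big).
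\]
The errors have a bounded sum over $k\ge k_1$. Hence $\E E_n\le C(n/k_1)^2(k_1/m)^4$, as claimed.
\end{proof}

\begin{proof}[Proof of Lemma {\rm\ref{le:micro}}]
For $u\ge1$ put $\mathcal Z_u^a=\sum_{m\le k<um}\alpha_ke^{i(k-m)c_a}$. These are martingales with independent increments, and $\E\mathcal Z_u^a\mathcal Z_u^b=0$. We have $\E|\mathcal Z_u^a|^2\to\frac2\beta\log u$. Since $\E|\alpha_k|^2$ is decreasing, summation by parts gives
\[
\E\mathcal Z_u^a\overline{\mathcal Z_u^b}=O\big(1/(m\,d(c_a,c_b))\big)\to0\qquad(a\ne b).
\]
By the functional central limit theorem, the $\mathcal Z^a$ converge jointly to the processes $\int_1^u\sqrt{2/(\beta v)}\,d\mathcal B_v^a$. Here the $\mathcal B^a$ are independent complex Brownian motions with $\E|\mathcal B_v^a|^2=v$.

At $\theta=c_a+x/m$, the recursion reads
\[
\xi_{k+1}-\xi_k=-we^{i(k-m)x/m-2i\im\xi_k}\,\alpha_ke^{i(k-m)c_a}+\epsilon_k.
\]
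The $\epsilon_k$ are martingale differences of variance $O(k^{-2})$, so their partial sums tend to zero uniformly in probability. The coefficient is bounded, Lipschitz in $\xi_k$, and continuous in $(x,w)$. The driving martingales are bounded in $L^2$ on bounded time intervals. By the stability theorem for stochastic differential equations \cite[Theorem 5.4]{KP}, any finite collection of these recursions converges jointly to the unique strong solutions of
\[
d\xi_u=-\sqrt{2/(\beta u)}\,we^{i(u-1)x-2i\im\xi_u}\,d\mathcal B_u^a,\qquad\xi_1=0.
\]
Solutions with different indices $a$ are functions of independent Brownian motions. Each solution is a conformal martingale with deterministic bracket. Its value at $u=e^r$ is therefore a rotation invariant complex Gaussian with $\E|\xi|^2=2r/\beta$.
\end{proof}

\end{document}
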